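\documentclass[10pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\FF}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fq}{\mathfrak q}
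\newcommand{\fz}{\mathfrak z}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\bs}{\backslash}

\begin{document}

\title[Failure of the limit multiplicity formula]{On the Failure of the Limit Multiplicity Formula for Towers of Cusped Hyperbolic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the continuous terms of the trace formula can absorb the entire principal series. For every $n\geq 3$ and every isotropic integral quadratic form of signature $(n,1)$, we construct a finite index subgroup of the orthogonal group and a tower of normal subgroups in it, with trivial intersection, along which the normalized discrete multiplicities of the unitary principal series tend to zero. Thus the DeGeorge--Wallach theorem does not extend to non-uniform lattices. The tower comes from a theorem of Phillips--Sarnak type, valid in all these dimensions and for all $K$-types: almost every member of a suitable torus of unitary characters carries only finitely many cusp forms of each $K$-type. The proof continues a family of cusp forms analytically around a character at which cusps open, and shows that the result violates Green's formula.
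\end{abstract}

\maketitle

\section{Introduction}

Arthur's truncated trace $J^T(f)$ is the integral of an automorphic kernel from which the contributions of the cusps have been subtracted \cite{Ar78}. With applications of the trace formula in view, Asgari and Kaveh \cite{AK21} isolated the statements about polytopes that underlie its convergence and its polynomial dependence on $T$. Most applications concern the discrete spectrum. They need a third property, which is not formal: the contribution of the continuous spectrum to $J^T(f)$ should be small.

The purpose of this paper is to show that the third property can fail completely, for arithmetic lattices and in rank one, where the truncating polytope is a segment. We first recall the standard way of measuring it.

\subsection*{The limit multiplicity problem}
Let $\Gamma$ be a lattice in a connected linear semisimple Lie group $G$. Let $m(\pi,\Gamma)$ be the multiplicity of an irreducible representation $\pi$ in $L^2(\Gamma\bs G)$, and put
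\[
\mu_\Gamma=\frac1{\vol(\Gamma\bs G)}\sum_\pi m(\pi,\Gamma)\,\delta_\pi .
\]
A \emph{tower} in $\Gamma$ is a descending sequence $(\Gamma_k)$ of normal subgroups of finite index with trivial intersection. If $\Gamma$ is cocompact, then $\mu_{\Gamma_k}$ converges to the Plancherel measure along every tower. This is due to DeGeorge and Wallach \cite{DW79} in rank one and to Delorme \cite{De86} in general.

For non-uniform arithmetic lattices the formula is known on regular discrete series packets, along every tower \cite{RS87}; see also \cite{Sa89}. On the whole unitary dual it is known for congruence subgroups of several families of groups \cite{FLM15,FL18}, and for congruence subgroups in general under a bound on the winding numbers of intertwining operators \cite{GLMS26}. The counterexamples recalled in \cite[\S1]{FLM15} have non-trivial intersection, so that the geometric side already has the wrong limit. This cannot happen in a tower. Indeed, over a fixed compact part of $\Gamma\bs G$, the kernel of $f\in C_c^\infty(G)$ on $\Gamma_k\bs G$ equals $f(1)$ on the diagonal once $k$ is large.

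\subsection*{Main results}
Let $n\geq3$. Let $L\cong\Z^{n+1}$ carry an integral symmetric bilinear form $(\cdot,\cdot)$ of signature $(n,1)$ which represents zero. Put $G=\SO_0(n,1)$ and $G(\Z)=G\cap\mathrm{GL}(L)$. For $n=3$ this covers the Bianchi groups up to commensurability.

Let $K=\SO(n)$ and $M=\SO(n-1)$. Let $\Pi$ be the set of unitary principal series representations $\pi_{\sigma,r}$, with $\sigma\in\widehat M$ and $r>0$. It is a disjoint union of half-lines. It carries the whole Plancherel measure if $n$ is odd, and all of it except the discrete series if $n$ is even.

\begin{theorem*}[Towers]
There are a finite index subgroup $\Gamma\subset G(\Z)$ and a tower $(\Gamma_k)$ in $\Gamma$ such that
\[
\lim_{k\to\infty}\mu_{\Gamma_k}(\cA)=0\qquad\text{for every compact set }\cA\subset\Pi .
\]
In particular, the limit multiplicity formula fails for this tower.
\end{theorem*}

The groups $\Gamma_k$ are built by alternating congruence covers with abelian covers of large degree. The abelian covers are controlled by our second result. Write $L^2(\Gamma\bs G,\chi)$ for the representation induced from a unitary character $\chi$ of $\Gamma$.

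\begin{theorem*}[Dissolution]
There are a finite index subgroup $\Gamma\subset G(\Z)$ and an $(n-1)$-dimensional torus of unitary characters of $\Gamma$ such that, for almost every $\chi$ in the torus, no member of $\Pi$ is a subrepresentation of $L^2(\Gamma\bs G,\chi)$.

For these $\chi$, the twisted Laplacian on $\Gamma\bs\HH^n$ has no eigenvalue greater than $(n-1)^2/4$, and there are only finitely many linearly independent cusp forms of each $K$-type. In particular, Weyl's law fails for every $K$-type.
\end{theorem*}

The strategy of the proof is as follows. Our characters are trivial on some cusps, which we call open, and vary on the others. If cusp forms exist for a set of characters of positive measure, then they form an analytic family. We follow the family along a segment to a character at which a chosen Fourier mode has frequency zero.

The vanishing of the constant terms at the open cusps forces the eigenvalue to be an algebraic function of the parameter near this point. We can therefore circle the point in the complex domain and return with the original character and eigenvalue. The Fourier mode, however, does not return to itself, and Green's formula shows that it had to be zero. Every mode of one cusp can be treated in this way, so the family vanishes.

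Many cusps open at the same character, and algebraicity requires a block of the scattering matrix to be injective. We secure this by a geometric condition: each of these cusps should have an open cusp as a \emph{private neighbor}. Section \ref{sec-hyp} constructs manifolds satisfying the condition. Section \ref{sec-towers} shows that enough of it survives in normal covers.

We do not prove that Weyl's law fails on any single untwisted manifold, because our argument allows an exceptional set of characters which may contain all those of finite order. The tower is normal in $\Gamma$; we do not claim that it is normal in $G(\Z)$.

\subsection*{The simplest example}
Put $\rho=(n-1)/2$ and consider functions with Laplace eigenvalue $\rho^2+r^2$, $r>0$. A square-integrable Fourier mode of frequency $\eta\ne0$ is a multiple of $y^\rho K_{ir}(2\pi|\eta|y)$. Up to a constant, $K_{ir}$ equals $I_{-ir}-I_{ir}$. It is thus a superposition of an incoming and an outgoing wave of equal amplitude, and it carries no flux.

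Now let $|\eta|$ turn once around the origin. The two waves are multiplied by $e^{2\pi r}$ and $e^{-2\pi r}$, and the mode acquires a non-zero flux whose sign does not depend on the cusp. But the total flux of a solution on a hyperbolic manifold is zero. This is the contradiction which drives the proof.

\subsection*{Relation with earlier work}
Phillips and Sarnak \cite{PS85} discovered that cusp forms on hyperbolic surfaces tend to dissolve under deformation, and they studied deformations of the character in \cite{PS94}. Under hypotheses on multiplicities, Wolpert \cite{Wo94} and Luo \cite{Lu01} proved the generic disappearance of cusp forms and the generic failure of Weyl's law, respectively. Hillairet and Judge \cite{HJ18} proved unconditionally that a generic triangle with a cusp has no embedded Neumann eigenvalue. All of these results concern dimension two. In our dimensions the metric is rigid.

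The idea of exploiting a singular limit of an eigenvalue branch is central in \cite{Wo94,HJ18}. The particular limit in which a character opens a cusp was studied for surfaces by Selberg \cite{Se90} and by Bruggeman, Fraczek and Mayer \cite{BFM13}. The use of complex quasi-momenta to exclude eigenvalues goes back to Thomas \cite{Th73}. We use the pseudo-Laplacians of Lax and Phillips \cite{LP76} and Colin de Verdi\`ere \cite{CdV83}, and our characters come from Millson's hypersurfaces \cite{Mi76}.

\section{Preliminaries}

We use the upper half-space model $\HH^n=G/K=\{(x,y):x\in\R^{n-1},\,y>0\}$, with its Iwasawa decomposition $G=NAK$, and we put $h=\log y$.

\subsection{Cusps and characters}
Let $\Gamma\subset G$ be a torsion-free non-uniform lattice whose cusp stabilizers consist of translations, and let $X=\Gamma\bs\HH^n$. We fix disjoint horoball neighborhoods of the cusps. That of the cusp $j$ is written as $(\Lambda_j\bs\R^{n-1})\times\{y\geq1\}$, and its lifts to $\HH^n$ are called the \emph{horoballs over $j$}.

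Fix a finite family $\cS$ of classes in $H^1(X;\Z)$ and put $\ft=\R^\cS$. Each $a\in\ft$ gives a real cohomology class and a character $\chi_a(\gamma)=e^{2\pi i a(\gamma)}$. The restriction of $a$ to $\Lambda_j$ is given by a vector $a_j\in\R^{n-1}$. Choose closed $1$-forms $\omega_a$, linear in $a$, which represent these classes and equal $a_j\cdot dx$ in the cusp $j$.

A \emph{mode} is a pair $(j,\xi)$ with $\xi$ in the dual lattice $\Lambda_j^*$. Its \emph{frequency} at $a$ is $\xi+a_j$. A cusp $j$ is \emph{open} if $a_j=0$ for all $a\in\ft$. We write $\cO$ for the set of modes $(j,0)$ with $j$ open. A non-open cusp is \emph{soft} at $a$ if one of its modes has frequency zero, and $a$ is \emph{regular} if no cusp is soft. The non-regular points form a locally finite union of proper affine subspaces.

\subsection{Fourier modes}
Let $(\tau,V)$ be an irreducible representation of $K$. Let $\nabla$ be the canonical connection on the associated bundle over $X$, and put
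\[
\nabla^a=\nabla+2\pi i\,\omega_a,\qquad \Delta_a=(\nabla^a)^*\nabla^a,\qquad \fq_a(u)=\int_X|\nabla^au|^2 .
\]
Multiplication by $\exp(2\pi i\int\omega_a)$ identifies sections with $\chi_a$-automorphic $\tau$-spherical functions on $G$. Under this identification $\Delta_a$ is the Casimir operator, up to sign and an additive constant.

In the cusp $j$, trivialize the bundle by means of $NA$ and write
\[
u=\sum_{\xi\in\Lambda_j^*}y^\rho g_{j,\xi}(h)\,e^{2\pi i\,\xi\cdot x}.
\]
We also refer to the functions $g_{j,\xi}$ as the modes of $u$. The covariant derivatives along the orthonormal frame are $y\partial_y$ and $y\partial_{x_l}+iA_l$, where the $A_l$ are constant Hermitian matrices. Hence a mode of frequency $\eta$ contributes
\[
\vol(\Lambda_j\bs\R^{n-1})\int_0^\infty\Big(|g'+\rho g|^2+\sum_l|(2\pi e^h\eta_l+A_l)g|^2\Big)dh
\]
to $\fq_a(u)$, and the equation $\Delta_au=\lambda u$ becomes
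\begin{equation}\label{ode}
-g''+Q_\eta g=\lambda g,\qquad Q_\eta(h)=\rho^2+\sum_l(2\pi e^h\eta_l+A_l)^2 .
\end{equation}
All solutions of \eqref{ode} are entire in $h$, and
\begin{equation}\label{scale}
Q_{e^\zeta\eta}(h)=Q_\eta(h+\zeta)\qquad(\zeta\in\C).
\end{equation}
For real $\eta\neq0$ the potential tends to $+\infty$. The solutions that are square-integrable at $+\infty$, which we call \emph{decaying}, therefore form a space of dimension $\dim V$ depending holomorphically on $\lambda\in\C$.

The constant matrix $Q_0$ acts on each $M$-type $\sigma$ of $V$ by a scalar $c_\sigma\geq\rho^2$. Let $\fz$ be the part of the center of the enveloping algebra which is invariant under the full orthogonal group. By Harish-Chandra's isomorphism, a character of $\fz$ is a multiset of squares. If $v\in V$ is of type $\sigma$, then $y^{\rho+\nu}v$ is an eigenfunction of $\fz$ with multiset
\begin{equation}\label{multiset}
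\{\nu^2,b_1^2,b_2^2,\dots\},
\end{equation}
where the \emph{real} vector $(b_l)$ is the infinitesimal character of $\sigma$. Its Laplace eigenvalue is $\lambda=c_\sigma-\nu^2$.

We say that a section is \emph{of type $(\sigma,\lambda)$} if $\fz$ acts on it by this character. This is a system of differential equations, polynomial in $a$ and $\lambda$, which includes $\Delta_au=\lambda u$ and is inherited by each mode. Each copy of a member of $\Pi$ with parameter $r$ in $L^2(\Gamma\bs G,\chi_a)$ gives a square-integrable section of type $(\sigma,c_\sigma+r^2)$. Here $\tau$ and $\sigma$ can be chosen to depend only on the half-line containing the representation.

For real $\eta$ and $\lambda$, the \emph{flux}
\[
F(g)=\operatorname{Im}\langle g'(h),g(h)\rangle
\]
of a solution of \eqref{ode} is independent of $h\in\R$. It vanishes for decaying solutions. If $a$ and $\lambda$ are real and $\Delta_au=\lambda u$ on $X$, then Green's formula on the compact part of $X$ gives
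\begin{equation}\label{green}
\sum_j\vol(\Lambda_j\bs\R^{n-1})\sum_\xi F(g_{j,\xi})=0 .
\end{equation}

\begin{lemma}\label{lem-flux}
Let $\eta$ be real and $\lambda=c_\sigma+r^2$ with $r>0$. A mode $g$ of frequency $\eta$ and type $(\sigma,\lambda)$ has the form $g=g_++g_-$, where $g_\pm$ solves \eqref{ode} and equals $e^{\pm irh}$ times a power series in $e^h$. The constant term $v_\pm$ of this series determines $g_\pm$, and
\[
F(g)=r\big(|v_+|^2-|v_-|^2\big).
\]
If $\eta=0$, then $g$ is square-integrable at $+\infty$ only if $g=0$.
\end{lemma}

\begin{proof}
Equation \eqref{ode} has a regular singular point at $y=0$. Its exponents are the square roots of the eigenvalues of $Q_0-\lambda$, so they are real or purely imaginary. By the method of Frobenius, the solution space is a direct sum of one subspace for all the real exponents and one for each non-zero imaginary exponent $\nu$. The latter consists of $y^\nu$ times power series in $y$, each determined by its constant term.

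The elements of $\fz$ act on the mode by matrix polynomials in $y\partial_y$ and $y\eta$. They therefore preserve this decomposition, and each component of $g$ is of type $(\sigma,\lambda)$. The leading term at $y=0$ of a non-zero component satisfies the same equations with $\eta=0$. Removing any logarithms by applying powers of $y\partial_y-\nu$, we obtain a non-zero function $y^{\rho+\nu}v$ of type $(\sigma,\lambda)$.

Since $-r^2$ is the only negative entry in the multiset of this type, \eqref{multiset} forces $\nu=\pm ir$. The flux is computed by letting $h\to-\infty$. For $\eta=0$ we simply have $g=v_+e^{irh}+v_-e^{-irh}$.
\end{proof}

\subsection{Analytic families}\label{subsec-families}
Let $\cP$ be a finite set of modes. A real $a$ is \emph{$\cP$-regular} if every mode outside $\cP$ has non-zero frequency. A \emph{$\cP$-solution} is a smooth solution of $\Delta_au=\lambda u$ on $X$ with
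\begin{equation}\label{energy}
\sum_{(j,\xi)\notin\cP}\int_0^\infty\big(|g_{j,\xi}'|^2+(1+|\xi|^2)e^{2h}|g_{j,\xi}|^2\big)\,dh<\infty .
\end{equation}
No growth condition is imposed on the modes in $\cP$. The definition makes sense for complex $a$, since $\Delta_a$ is polynomial in $a$.

Let $\cD$ be the Hilbert space of locally $H^1$ sections satisfying \eqref{energy}, in which the modes in $\cP$ are retained only for $h\leq1$. Let $\cD_0\subset\cD$ be the subspace, of finite codimension, where these modes vanish at $h=1$.

If $a$ is $\cP$-regular, then $\fq_a+C\|\cdot\|_2^2$ is equivalent to the squared norm of $\cD$ for large $C$, and $\cD$ embeds compactly in $L^2$. Hence $\fq_a$ on $\cD_0$ defines a non-negative self-adjoint operator $\Delta_a^\cP$ with compact resolvent, the \emph{pseudo-Laplacian}. These operators form an analytic family of type (B) in the sense of Kato. A $\cP$-solution whose modes in $\cP$ vanish is an eigenfunction of $\Delta_a^\cP$.

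The sesquilinear form of $\Delta_a-\lambda$ also defines a holomorphic family of Fredholm operators $\cD\to\cD_0^*$, for $\lambda\in\C$ and $a$ in a complex neighborhood of the $\cP$-regular set. Its kernel is the space of $\cP$-solutions, since a mode in $\cP$ extends uniquely past $h=1$ by \eqref{ode}.

\begin{lemma}\label{lem-analytic}
Let $(a,\lambda)$ vary in this domain, holomorphically in a parameter $z$. Consider the space of $\cP$-solutions of type $(\sigma,\lambda)$ for which the Cauchy data of each mode in $\cP$ lie in a prescribed subspace depending holomorphically on $z$.

For each $k$, the set of $z$ at which this space has dimension at least $k$ is analytic. The spaces vary continuously along any set on which their dimension is constant. In particular, if $z$ ranges over a connected Riemann surface, then the dimension is constant outside a discrete set.
\end{lemma}

\begin{proof}
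Locally, the Fredholm property reduces the equation $\Delta_au=\lambda u$ to a linear system in finitely many unknowns with holomorphic coefficients. The remaining conditions can be tested against smooth compactly supported sections, so they add further equations of the same kind. The assertions follow by considering minors.
\end{proof}

\section{Dissolution}\label{sec-diss}

We begin with the geometric hypothesis. For a non-open cusp $j$, put $\fk_j=\{a\in\ft:a_j=0\}$. Let $D(j)$ be the set of non-open cusps $j'$ with $\fk_j\subset\fk_{j'}$. It contains $j$.

\begin{definition}[Private neighbor and admissible family]\label{def-adm}
Let $D$ be a set of non-open cusps and let $j\in D$. An open cusp $o$ is a private neighbor of $j$ in $D$ if, for a horoball $B$ over $o$, the horoballs over $D$ closest to $B$ lie over $j$ and form a single orbit under the stabilizer of $B$.

The family $\cS$ is admissible if the horoball neighborhoods can be chosen so that the following hold.
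\begin{itemize}
\item[(a)] For some cusp $j_0$, the map $a\mapsto a_{j_0}$ is onto $\R^{n-1}$.
\item[(b)] For every non-open cusp $j$, each member of $D(j)$ has a private neighbor in $D(j)$.
\end{itemize}
\end{definition}

A private neighbor of $j$ in $D$ is also one in every subset of $D$ containing $j$.

\begin{theorem}\label{th-diss}
Suppose that $\cS$ is admissible. Then for almost every $a\in\ft$ there is no non-zero square-integrable section of type $(\sigma,\lambda)$ with $\lambda>c_\sigma$, for any $\tau$ and $\sigma$.
\end{theorem}

We prove the theorem after two lemmas. From now on $\tau$ and $\sigma$ are fixed.

\begin{lemma}\label{lem-inj}
Let $a$ be real, and let $\cP$ be the set of modes of frequency zero at $a$. Suppose that every soft cusp has a private neighbor in the set of soft cusps. If $\lambda$ is sufficiently negative, then every $\cP$-solution whose modes in $\cO$ vanish is zero.
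\end{lemma}

\begin{proof}
We work with $\chi_a$-automorphic functions. The character $\chi_a$ is trivial on the stabilizers of the open and the soft cusps. Let $\nu$ be the positive matrix $(Q_0-\lambda)^{1/2}$. It commutes with $\tau(M)$, and as $\lambda\to-\infty$ we have $\sqrt{-\lambda}\leq\nu\leq\sqrt{-\lambda}+o(1)$.

For $v\in V$, let $\Phi_v$ be the $\tau$-spherical function on $N\bs G$ which equals $y^{\rho+\nu}v$ on $A$. For a soft cusp $j$, let $E_j(v)$ be the Eisenstein series formed from $\Phi_v$ at $j$. It converges for sufficiently negative $\lambda$. Apart from the term $y^{\rho+\nu}v$ in the cusp $j$, it is bounded.

Let $u$ be a solution as in the statement. Its mode of frequency zero at a soft cusp $j$ is $e^{h\nu}v_j+e^{-h\nu}v_j'$. Hence $u-\sum_jE_j(v_j)$ is square-integrable with a negative eigenvalue, and so $u=\sum_jE_j(v_j)$.

We compute the constant term at an open cusp $o$, at height $y=1$, by the Bruhat decomposition. Let $w\in K$ represent the non-trivial Weyl element. Up to a positive factor, the constant term is
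\begin{equation}\label{ct}
c(\lambda)\sum_j\sum_{\delta}U_\delta\,e^{-d(\delta)(\rho+\nu)}v_j,\qquad c(\lambda)v=\int_N\Phi_v(wn)\,dn .
\end{equation}
Here $\delta$ runs over the horoballs over $j$, modulo the stabilizer of a fixed horoball over $o$, and $d(\delta)$ is the distance to that horoball. The matrix $U_\delta$ is the product of a value of $\chi_a$ and an element of $\tau(M)$, so it is unitary.

The height of $wn$ is $(1+|x|^2)^{-1}$, where $x\in\R^{n-1}$ is the coordinate of $n$. So the integral defining $c(\lambda)$ concentrates at $x=0$ as $\lambda\to-\infty$, and a scalar multiple of $c(\lambda)$ tends to $\tau(w)^{-1}$. In particular $c(\lambda)$ is invertible, and the double sum in \eqref{ct} must vanish.

Choose $j$ with $|v_j|$ maximal, and let $o$ be a private neighbor of $j$. Exactly one term of the double sum has the least distance $d_0$, and it belongs to $j$. Its norm is $(1+o(1))e^{-d_0(\rho+\sqrt{-\lambda})}|v_j|$. By dominated convergence, the other terms together are $o(1)$ times this quantity, uniformly in $u$. Therefore $v_j=0$, and $u=0$.
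\end{proof}

For regular $a$, let $\cV(a,\lambda)$ be the space of $\cO$-solutions of type $(\sigma,\lambda)$ whose modes in $\cO$ vanish. If $\lambda>c_\sigma$, then by Lemma \ref{lem-flux} this is the space of all square-integrable sections of type $(\sigma,\lambda)$. The next lemma is the key step.

\begin{lemma}\label{lem-monodromy}
Let $a(t)=a(0)+tb$, $0\leq t\leq1$, be a segment in $\ft$ with $a(1)$ regular. Suppose that at every point of the segment each soft cusp has a private neighbor in the set of soft cusps. Suppose that, for $t$ near $1$, the function $\lambda(t)>c_\sigma$ is real analytic and $\cV_t=\cV(a(t),\lambda(t))$ has constant positive dimension.

Then every mode whose frequency is zero at some point of the segment vanishes on $\cV_t$, for $t$ near $1$.
\end{lemma}

\begin{proof}
Let $t_1>t_2>\dots$ be the finitely many times at which $a(t)$ is not regular. Let $\cN_k$ be the set of modes outside $\cO$ whose frequency is zero at $t_k$. The frequency of $(j,\xi)\in\cN_k$ is $(t-t_k)b_j$, and $b_j\neq0$ because $a(1)$ is regular.

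We argue by induction on $k$. Assume that the modes in
\[
\cF=\cO\cup\cN_1\cup\dots\cup\cN_{k-1}
\]
vanish on $\cV_t$ for $t$ near $1$. Put $\cP=\cF\cup\cN_k$. The point $a(t)$ is $\cF$-regular for $t_k<t\leq1$ and $\cP$-regular for $t_k\leq t\leq1$.

\smallskip
\emph{Step 1: $\lambda(t)$ extends to a bounded analytic function on $(t_k,1]$.}
Near $t=1$, the number $\lambda(t)$ is an eigenvalue of $\Delta^\cF_{a(t)}$. The eigenvalues and normalized eigenfunctions of this family can be chosen analytic on all of $(t_k,1]$ by \cite[VII, Theorem 3.9 and Remark 4.22]{Ka76}. One of these countably many branches agrees with $\lambda(t)$ near $1$. We denote it again by $\lambda(t)$, and its eigenfunction by $\varphi$. Then
\[
\lambda'(t)=(\partial_t\fq_{a(t)})(\varphi).
\]

The modes outside $\cP$ have frequency $\gg1+|\xi|$ uniformly on $[t_k,1]$. Together with the region $h\leq1$, they therefore contribute $O(1+\lambda)$ to this derivative.

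It remains to consider a mode $g\in\cN_k$ on $h\geq1$. Write $s=t-t_k$ and $Q=Q_{sb_j}$. By \eqref{scale} we have $s\,\partial_sQ=\partial_hQ$. The derivative of $|g'|^2+\langle(\lambda-Q)g,g\rangle$ with respect to $h$ is $-\langle(\partial_hQ)g,g\rangle$, and $g$ decays. So the contribution of $g$ is a positive multiple of
\[
\int_1^\infty\langle(\partial_hQ)g,g\rangle\,dh=|g'(1)|^2+\langle(\lambda-Q(1))g(1),g(1)\rangle .
\]
This is non-negative as soon as $\lambda\geq\|Q(1)\|$, and $\|Q(1)\|$ is bounded in $t$.

Thus $\lambda'\geq-C(1+\lambda)$ whenever $\lambda\geq C$. Integrating downwards from $t=1$, we see that $\lambda(t)$ is bounded above. It is also non-negative.

\smallskip
\emph{Step 2: $\lambda(t)$ has a convergent Puiseux expansion at $t_k$.}
For $t$ in a complex neighborhood of $[t_k,1]$ and $\lambda\in\C$, let $\cK(t,\lambda)$ be the space of $\cP$-solutions of type $(\sigma,\lambda)$ whose modes in $\cF$ vanish. By Lemma \ref{lem-analytic}, the set $Z=\{(t,\lambda):\cK(t,\lambda)\neq0\}$ is analytic. It contains $(t,\lambda(t))$ for $t$ near $1$, and hence for all $t\in(t_k,1]$.

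By Lemma \ref{lem-inj}, the slice of $Z$ at $t=t_k$ omits all sufficiently negative $\lambda$. The slice is therefore discrete. The limit points of $\lambda(t)$ as $t\downarrow t_k$ form a non-empty interval in it, so $\lambda(t)$ has a limit $\lambda_*$.

Near $(t_k,\lambda_*)$, the set $Z$ lies in the zero set of a holomorphic function which does not vanish identically on $t=t_k$. By the theorems of Weierstrass and Puiseux, there is an integer $q\geq1$ such that $\lambda(t_k+s^q)$ extends holomorphically to $s=0$.

\smallskip
\emph{Step 3: continuation around $t_k$.}
Write $t=t_k+e^\zeta$ and $\zeta_1=\log(1-t_k)$. By Steps 1 and 2, the function $\widetilde\lambda(\zeta)=\lambda(t)$ extends holomorphically to a connected open set $\cU$ which contains a left half-plane and the two half-lines
\[
(-\infty,\zeta_1]\qquad\text{and}\qquad(-\infty,\zeta_1]+2\pi iq .
\]
It takes the same values at corresponding points of the half-lines. We choose $\cU$ so small that $t$ stays in the neighborhood of Step 2.

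For $\zeta\in\cU$, let $\cW(\zeta)$ be the subspace of $\cK(t,\widetilde\lambda(\zeta))$ on which each mode $(j,\xi)\in\cN_k$ has the form
\[
g(h)=W(h+\zeta),
\]
with $W$ a decaying solution of \eqref{ode} of frequency $b_j$ and eigenvalue $\widetilde\lambda(\zeta)$. By \eqref{scale}, this is a holomorphic condition on the Cauchy data of $g$. Let $\cW_0(\zeta)\subset\cW(\zeta)$ be the subspace on which these modes vanish. For real $\zeta$ near $\zeta_1$ we have $\cW(\zeta)=\cV_t$.

Now take $\zeta=\zeta'+2\pi iq$, with $\zeta'$ real and near $\zeta_1$. Then $t$ is real and $\widetilde\lambda(\zeta)=c_\sigma+r^2$ with $r>0$. Let $g=g_++g_-$ be a mode in $\cN_k$ of some $u\in\cW(\zeta)$, decomposed as in Lemma \ref{lem-flux}. The function
\[
W(h+\zeta')=g(h-2\pi iq)=e^{2\pi rq}g_+(h)+e^{-2\pi rq}g_-(h)
\]
is a decaying solution of real frequency, so its flux is zero. This gives $|v_-|^2=e^{8\pi rq}|v_+|^2$, whence
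\[
F(g)=-r\,(e^{8\pi rq}-1)\,|v_+|^2\leq0,
\]
with equality only if $g=0$. Every other mode of $u$ vanishes or decays, and has no flux. By \eqref{green}, all the modes of $u$ in $\cN_k$ vanish.

Hence $\cW=\cW_0$ on an interval in $\cU$. By Lemma \ref{lem-analytic}, the two spaces have the same dimension outside a discrete subset of $\cU$. Returning to the real half-line, we find that the modes in $\cN_k$ vanish on $\cV_t$ for a dense set of $t$ near $1$. By continuity they vanish for all $t$ near $1$. This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-diss}]
There are countably many pairs $(\tau,\sigma)$, so it is enough to treat one. Consider the set of $(a,\lambda)$ with $a$ regular, $\lambda>c_\sigma$ and $\cV(a,\lambda)\neq0$. It is real analytic by Lemma \ref{lem-analytic}, so it is a countable union of analytic submanifolds. Its fibers over $\ft$ are discrete, because $\Delta_a^\cO$ has compact resolvent.

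Suppose that its projection to $\ft$ has positive measure. By Sard's theorem, one of the submanifolds then contains the graph of an analytic function $\lambda(a)$ over an open set $\Omega$ of regular points. After shrinking $\Omega$, we may assume that $\dim\cV(a,\lambda(a))$ is constant.

We now choose segments in general position. For non-open $j$ put $Y_{j,\xi}=\{a:a_j=-\xi\}$. This set is either empty or a translate of $\fk_j$. By Definition \ref{def-adm}(a), $Y_{j_0,\xi}$ is non-empty for every $\xi\in\Lambda_{j_0}^*$. Choose a point $a^\xi$ on it which lies on no $Y_{j,\xi'}$ other than those containing $Y_{j_0,\xi}$. Then every cusp which is soft at $a^\xi$ belongs to $D(j_0)$.

Consider the affine subspaces of codimension at least two which are intersections of one or two of the $Y_{j,\xi'}$. Together with any $a^\xi$, each of them spans a proper affine subspace. Choose $a\in\Omega$ outside these countably many spans. A non-regular point in the interior of the segment from $a^\xi$ to $a$ then lies on a hyperplane $Y_{j,\xi'}$, and any other $Y_{j',\xi''}$ through it is the same hyperplane. The cusps which are soft at such a point all belong to $D(j)$.

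By Definition \ref{def-adm}(b), Lemma \ref{lem-monodromy} applies to each of these segments. It shows that every mode $(j_0,\xi)$ vanishes on $\cV(a,\lambda(a))$. So the elements of this space vanish in the cusp $j_0$, and by unique continuation they are zero. This is a contradiction.
\end{proof}

\section{Hypersurfaces}\label{sec-hyp}

In this section we construct an admissible family. Let $\Gamma(m)\subset G(\Z)$ be the principal congruence subgroup of level $m$. For $m\geq3$ it is torsion-free and its cusp stabilizers consist of translations.

A primitive $v\in L$ with $(v,v)>0$ defines a cooriented hyperplane $v^\perp\subset\HH^n$, whose stabilizer in $G(\Z)$ acts on it with finite covolume. A vector $w$ on the positive light cone defines a horoball, and the distance between the horoballs of $w$ and $w'$ is $\log|(w,w')|$ up to an additive constant. The cusp points are the rational isotropic lines. We write $\Gamma_w$ for the stabilizer of $w$ in a group $\Gamma$.

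A hypersurface \emph{meets} a cusp if one of its lifts passes through a corresponding cusp point. By a \emph{system} in $\Gamma\bs\HH^n$ we mean a finite set of embedded cooriented hypersurfaces, each the image of some $v^\perp$, with the following property: two lifts of the same hypersurface through a common cusp point are parallel and equally cooriented.

Intersection numbers make a system into a family $\cS$ of integral classes. The class of a hypersurface is non-zero on a cusp exactly when the hypersurface meets that cusp. In a finite cover, the components of the preimages of the members of a system again form a system.

We need one result from geometric group theory.

\begin{theorem}\label{th-sep}
Let $\Gamma_1$ be a torsion-free subgroup of finite index in $G(\Z)$. If $H,H'\subset\Gamma_1$ are geometrically finite, then $H'H$ is closed in the profinite topology of $\Gamma_1$.
\end{theorem}

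Indeed, geometrically finite subgroups of $\Gamma_1$ are separable by Bergeron, Haglund and Wise \cite[Theorem 1.4]{BHW11}. They are the relatively quasiconvex subgroups \cite[Corollary 1.6]{Hr10}. For a group which is hyperbolic relative to virtually abelian subgroups, Minasyan and Mineh \cite[Corollary 1.4]{MM22} show that separability of these subgroups implies separability of their double cosets.

\begin{proposition}\label{prop-base}
There are a finite index subgroup $\Gamma\subset G(\Z)$ and a system of $n-1$ hypersurfaces in $\Gamma\bs\HH^n$ such that Definition \ref{def-adm}(a) holds and every non-open cusp has a private neighbor in the set of all non-open cusps.
\end{proposition}

\begin{proof}
\emph{Step 1: the hypersurfaces.}
Choose a primitive isotropic $w_0\in L$. Choose primitive vectors $v_1,\dots,v_{n-1}$ orthogonal to $w_0$ whose images form a rational basis of $w_0^\perp/w_0$. Choose one more primitive vector $v_0$ of positive norm with
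\[
(v_0,v_l)^2>(v_0,v_0)(v_l,v_l)\qquad(l\geq1).
\]
This says that $v_0^\perp$ has positive distance from the other hyperplanes, and it holds for a small hemisphere away from them.

Let $\Gamma_1=\Gamma(m)$, where $m\geq3$ and $m>2|(v_l,v_{l'})|$ for all $l,l'\geq0$. For $\gamma\in\Gamma_1$, the integer $(\gamma v_l,v_{l'})$ is congruent to $(v_l,v_{l'})$ modulo $m$. So it is either equal to $(v_l,v_{l'})$ or larger in absolute value.

It follows that the images $\Sigma_l$ of the $v_l^\perp$ form a system, and that $\Sigma_0$ shares neither a point nor a cusp with any $\Sigma_l$, $l\geq1$. On the cusp $w_0$, the class of $\Sigma_l$ is a non-zero multiple of $(v_l,\cdot)$ for $l\geq1$. These restrictions form a basis.

Let $C$ be the component of the complement in $\HH^n$ of the lifts of $\Sigma_0$ which contains $v_1^\perp,\dots,v_{n-1}^\perp$. Let $H$ be its stabilizer in $\Gamma_1$. The set $C$ is convex, and both $H\bs C$ and its boundary have finite volume. Hence $H$ is geometrically finite \cite{Bo93}. Its domain of discontinuity $\Omega_H$ contains the discs cut off by the boundary hyperplanes of $C$, and so is not empty.

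Let $w_1,\dots,w_k$ represent the cusps met by $\Sigma_1,\dots,\Sigma_{n-1}$, with horoballs contained in $C$. Then $(\Gamma_1)_{w_j}\subset H$ for all $j$.

\smallskip
\emph{Step 2: the neighbors.}
Let $o_1,\dots,o_k$ be isotropic vectors pointing into $\Omega_H$. Consider the products
\[
\prod_{i=1}^k|(o_i,w^{(i)})|,
\]
where $(w^{(1)},\dots,w^{(k)})$ consists of one vector from each orbit $Hw_j$, in any order.

These orbits are discrete and point into the limit set of $H$. So only finitely many tuples compete for the minimum, locally uniformly in $(o_i)$. Two different tuples give equal products only on a nowhere dense set. We may therefore choose rational $o_i$ for which the minimum is attained by exactly one tuple. After renumbering and changing representatives, this tuple is $(w_1,\dots,w_k)$.

Put $d_{ij}=\min_{w\in Hw_j}\log|(o_i,w)|$. Give the edge $i\to j$, for $i\neq j$, the weight $d_{ij}-d_{ii}-\varepsilon$. By uniqueness of the minimum, every cycle has positive weight if $\varepsilon>0$ is small. Let $e_i$ be the least weight of a path starting at $i$, the empty path included. Then
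\[
d_{ij}+e_j\geq d_{ii}+e_i+\varepsilon\qquad(i\neq j).
\]
Replace each $w_j$ by $\exp(e_j)w_j$, and then multiply all of them by one large constant so that their horoballs are small. We obtain
\begin{equation}\label{nearest}
|(o_i,w)|>|(o_i,w_i)|\qquad\text{for all }w\in\textstyle\bigcup_jHw_j,\ w\neq w_i .
\end{equation}

\smallskip
\emph{Step 3: the cover.}
Put $P_i=(\Gamma_1)_{o_i}$. The vectors $w\in\bigcup_j\Gamma_1w_j$ with $|(o_i,w)|\leq|(o_i,w_i)|$ form finitely many $P_i$-orbits. Choose representatives of the form $gw_j$ with $g\in\Gamma_1$.

By Theorem \ref{th-sep}, there is a normal subgroup $\Gamma_2$ of finite index in $\Gamma_1$ such that, for every $i$ and each of its finitely many $g$, we have $g\in P_iH\Gamma_2$ only if $g\in P_iH$. Put $\Gamma=H\Gamma_2$.

The manifold $H\bs C$ embeds in $\Gamma\bs\HH^n$, and we take as our system the images of $v_1^\perp,\dots,v_{n-1}^\perp$, which lie in it. Definition \ref{def-adm}(a) holds at $w_0$, and the non-open cusps are exactly those of $w_1,\dots,w_k$.

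Suppose that $\gamma\in\Gamma$ and $|(o_i,\gamma w_j)|\leq|(o_i,w_i)|$. Then $\gamma\in P_i\,g\,(\Gamma_1)_{w_j}$ for one of our representatives. Since $(\Gamma_1)_{w_j}\subset H$, we get $g\in P_i\Gamma$, and hence $g\in P_iH$. So $\gamma w_j=\theta w$ with $\theta\in P_i$ and $w\in Hw_j$.

By \eqref{nearest}, $j=i$ and $w=w_i$. Then $\theta\in\gamma(\Gamma_1)_{w_i}\subset\Gamma$, and so $\gamma w_j\in\Gamma_{o_i}w_i$. In particular no $\gamma w_j$ is proportional to $o_i$. Thus $o_i$ is an open cusp, and it is a private neighbor of the cusp $w_i$.
\end{proof}

\begin{proof}[Proof of the Dissolution Theorem]
The system of Proposition \ref{prop-base} is admissible, so the first assertion follows from Theorem \ref{th-diss}.

For trivial $\tau$ we have $c_\sigma=\rho^2$, and every eigenfunction with eigenvalue $\lambda$ is of type $(\sigma,\lambda)$. This gives the second assertion.

For general $\tau$ and regular $a$, the cusp forms are eigenfunctions of $\Delta^\cO_a$, and they generate a direct sum of irreducible representations. By the subquotient theorem, each summand gives sections of type $(\sigma,\lambda)$ for some $M$-type $\sigma$ of $\tau$. By Theorem \ref{th-diss}, all the eigenvalues which occur are at most $\max_\sigma c_\sigma$. Since $\Delta^\cO_a$ has compact resolvent, the space of cusp forms is finite dimensional.
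\end{proof}

\section{Towers}\label{sec-towers}

We keep the group $\Gamma$, the system and the horoballs of Proposition \ref{prop-base}. For a normal subgroup $\Gamma'$ of finite index in $\Gamma$, let $\cS(\Gamma')$ be the system of all components of the preimages of our hypersurfaces in $\Gamma'\bs\HH^n$. The group $\Gamma$ permutes its members and preserves their coorientations. Its open cusps are those lying over open cusps of $\Gamma$, and it satisfies Definition \ref{def-adm}(a).

In such a cover an open cusp is in general adjacent to many non-open ones. We will show that each of the sets $D(j)$ is nevertheless sparse enough.

\subsection{Admissibility in normal covers}
In this subsection cusp points are represented by primitive isotropic vectors $w\in L$. The group $\Gamma_w$ consists of the transformations
\begin{equation}\label{eichler}
\theta_x(v)=v+(v,x)w-(v,w)x-\tfrac12(x,x)(v,w)w,
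\end{equation}
with $x$ in a full lattice in the rational space $w^\perp/w$.

There are finitely many cusps. Hence, for all large primes $p$ and all $w$, the form is non-degenerate on $L/pL$ and the image of $\Gamma_w$ modulo $p$ consists of all the $\theta_x$ with $x\in w^\perp/w$ over $\FF_p$. We may also assume that $p$ divides none of the numbers $(v_l,v_l)$, and none of the numbers $(o_i,w_i)$ computed with primitive vectors.

\begin{lemma}\label{lem-modp}
Let $p$ be a sufficiently large prime, and consider the system $\cS(\Gamma\cap\Gamma(p))$. Let $j$ be a non-open cusp and $j'\in D(j)$. If $w$ and $w'$ represent $j$ and $j'$, then they are proportional modulo $p$.
\end{lemma}

\begin{proof}
An element $\theta\in\Gamma_w$ acts on the cover, and it maps the cusp $j$ to itself by a translation. So for every member $\Sigma$ of the system we have
\[
[\theta\Sigma]-[\Sigma]\in\fk_j\subset\fk_{j'} .
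\]
Therefore the non-empty set of members meeting $j'$ is stable under $\Gamma_w$. It is also stable under $\Gamma_{w'}$.

Each member has a primitive normal vector which is well defined modulo $p$. Let $T\subset L/pL$ be the set of normal vectors of the members meeting $j'$. It is stable under $\Gamma_w$ and $\Gamma_{w'}$, and its elements are non-isotropic and orthogonal to $w'$.

By \eqref{eichler}, the $\Gamma_{w'}$-orbit of $v\in T$ is $v+\FF_pw'$. The lifts of our hypersurfaces through $w'$ form at most $c$ orbits under $\Gamma_{w'}$, where $c$ depends only on $\Gamma$ and its system. Hence $|T|\leq cp$. Assume $p>c$, so that $|T|<p^2$.

If some $v\in T$ had $(v,w)\neq0$, then its $\Gamma_w$-orbit would have $p^{n-1}\geq p^2$ elements. So $T$ is orthogonal to $w$, and the $\Gamma_w$-orbit of each $v\in T$ is $v+\FF_pw$. Thus $T$ is stable under translation by $\FF_pw+\FF_pw'$. Since $|T|<p^2$, this subspace is a line.
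\end{proof}

\begin{proposition}\label{prop-normal}
Let $P$ be a product of distinct, sufficiently large primes. Let $\Gamma'\subset\Gamma\cap\Gamma(P)$ be normal of finite index in $\Gamma$, and suppose that
\begin{equation}\label{nounwrap}
\Gamma'_o=\Gamma_o\cap\Gamma(P)\qquad\text{for every open cusp point }o .
\end{equation}
Then $\cS(\Gamma')$ is admissible.
\end{proposition}

\begin{proof}
Let $j$ be a non-open cusp of $\Gamma'$ and let $p\mid P$. The pullback of a class in $\cS(\Gamma\cap\Gamma(p))$ is a sum of classes in $\cS(\Gamma')$. So the relation $j'\in D(j)$ descends to the cover of level $p$. By Lemma \ref{lem-modp}, all vectors representing cusps in $D(j)$ are proportional modulo $p$.

Let $w'$ represent $j'\in D(j)$. By Proposition \ref{prop-base} there is an open cusp point $o$ such that the non-open horoballs closest to that of $o$ are those of the vectors $\theta w'$, $\theta\in\Gamma_o$. Moreover $(o,w')$ is prime to $P$.

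Suppose that $\theta w'$ also represents a cusp in $D(j)$. Then $\theta w'$ is proportional to $w'$ modulo each $p\mid P$. Pairing with $o$ shows that $\theta w'\equiv w'$, and \eqref{eichler} then shows that $\theta\equiv1$ modulo $p$. By \eqref{nounwrap}, $\theta\in\Gamma'_o$. So $o$ is a private neighbor of $j'$ in $D(j)$.
\end{proof}

\subsection{Characters of finite order}
Let $\Gamma'$ be as above and $\cS=\cS(\Gamma')$. For $d\geq1$, let $\Gamma'[d]$ be the kernel of the homomorphism $\Gamma'\to(\Z/d)^\cS$ given by intersection numbers. It is normal in $\Gamma$, and it contains $\Gamma'_o$ for every open cusp point $o$.

\begin{lemma}\label{lem-torsion}
If $\cS$ is admissible and $\cA\subset\Pi$ is compact, then $\mu_{\Gamma'[d]}(\cA)\to0$ as $d\to\infty$.
\end{lemma}

\begin{proof}
The space $L^2(\Gamma'[d]\bs G)$ is the direct sum of the spaces $L^2(\Gamma'\bs G,\chi)$, where $\chi$ runs over the characters $\chi_a$ with $a\in d^{-1}\Z^\cS/\Z^\cS$. Each of these characters arises from the same number of points $a$.

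Fix $\tau$, $\sigma$ and a compact interval $I\subset(c_\sigma,\infty)$. Let $m(a)$ be the total dimension of the spaces of square-integrable sections of type $(\sigma,\lambda)$, $\lambda\in I$. It is enough to show that the mean of $m(a)$ over the $d$-torsion points of the torus $\R^\cS/\Z^\cS$ tends to zero.

Let $Y$ be the union of the non-regular points and the points with $m(a)>0$. It is closed by Lemma \ref{lem-analytic}, and it has measure zero by Theorem \ref{th-diss}. The $d$-torsion points become equidistributed, so the proportion of them lying in $Y$ tends to zero. By the Cauchy--Schwarz inequality, it remains to bound the mean of $m(a)^2$ independently of $d$.

Let $a$ range over a bounded fundamental domain. The sections counted by $m(a)$ have no modes of frequency zero, by Lemma \ref{lem-flux}. Impose Neumann conditions at $h=0$. The compact part then has $O(1)$ eigenvalues below $\max I$.

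On a mode of frequency $\eta\neq0$, the quadratic form is bounded below by a constant times
\[
\int_0^\infty\big(|g'|^2+(e^{2h}|\eta|^2-C)|g|^2\big)\,dh .
\]
Such a mode contributes $O(1+\log^+|\eta|^{-1})$ eigenvalues, and none if $|\eta|$ is large. Thus
\[
m(a)\ll1+\sum_{j\text{ non-open}}\log^+f_j(a)^{-1},
\]
where $f_j(a)$ is the least length of a non-zero frequency at the cusp $j$.

At a $d$-torsion point we have $f_j(a)\gg1/d$. Choose $x\in\Lambda_j$ such that the integral linear form $a\mapsto a_j\cdot x$ is non-zero. If $f_j(a)\leq\varepsilon$, then $a_j\cdot x$ is within $O(\varepsilon)$ of an integer. This happens for a proportion $O(\varepsilon+1/d)$ of the $d$-torsion points. So the proportion with $f_j(a)\leq\varepsilon$ is $O(\varepsilon)$ for every $\varepsilon>0$, and the mean of $(\log^+f_j^{-1})^2$ is bounded.
\end{proof}

\subsection{Construction of the tower}

\begin{proof}[Proof of the Tower Theorem]
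Choose distinct, sufficiently large primes $p_1,p_2,\dots$. Choose compact sets $\cA_1\subset\cA_2\subset\dots$ in $\Pi$ such that every compact subset of $\Pi$ lies in one of them.

Starting from $\Gamma_0=\Gamma$, define inductively
\[
\Gamma_k'=\Gamma_{k-1}\cap\Gamma(p_k),\qquad \Gamma_k=\Gamma_k'[d_k],
\]
where $d_k$ is still to be chosen. All these groups are normal of finite index in $\Gamma$.

Passing from $\Gamma_k'$ to $\Gamma_k$ does not change the stabilizers of the open cusp points. By induction, $\Gamma_k'$ therefore satisfies \eqref{nounwrap} with $P=p_1\cdots p_k$. By Proposition \ref{prop-normal}, the system $\cS(\Gamma_k')$ is admissible. By Lemma \ref{lem-torsion}, we can choose $d_k$ so that
\[
\mu_{\Gamma_k}(\cA_k)<1/k .
\]

Since $\Gamma_k\subset\Gamma(p_k)$, the intersection of the $\Gamma_k$ is trivial. So $(\Gamma_k)$ is a tower, and $\mu_{\Gamma_k}(\cA)\to0$ for every compact $\cA\subset\Pi$. Every non-degenerate interval in $\Pi$ has positive Plancherel measure, so the limit multiplicity formula fails.
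\end{proof}

\begin{thebibliography}{GLMS26}

\bibitem[Ar78]{Ar78}
J. Arthur.
\textit{A trace formula for reductive groups. I. Terms associated to classes in $G(\Q)$.}
Duke Math. J. 45 (1978), 911--952.

\bibitem[AK21]{AK21}
M. Asgari and K. Kaveh.
\textit{On combinatorics of the Arthur trace formula, convex polytopes, and toric varieties.}
arXiv:2103.16837.

\bibitem[BHW11]{BHW11}
N. Bergeron, F. Haglund, and D. T. Wise.
\textit{Hyperplane sections in arithmetic hyperbolic manifolds.}
J. London Math. Soc. (2) 83 (2011), 431--448.

\bibitem[Bo93]{Bo93}
B. H. Bowditch.
\textit{Geometrical finiteness for hyperbolic groups.}
J. Funct. Anal. 113 (1993), 245--317.

\bibitem[BFM13]{BFM13}
R. Bruggeman, M. Fraczek, and D. Mayer.
\textit{Perturbation of zeros of the Selberg zeta function for $\Gamma_0(4)$.}
Exp. Math. 22 (2013), 217--242.

\bibitem[CdV83]{CdV83}
Y. Colin de Verdi\`ere.
\textit{Pseudo-laplaciens. II.}
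Ann. Inst. Fourier 33 (1983), 87--113.

\bibitem[DW79]{DW79}
D. L. DeGeorge and N. R. Wallach.
\textit{Limit formulas for multiplicities in $L^2(\Gamma\bs G)$. II. The tempered spectrum.}
Ann. of Math. (2) 109 (1979), 477--495.

\bibitem[De86]{De86}
P. Delorme.
\textit{Formules limites et formules asymptotiques pour les multiplicit\'es dans $L^2(G/\Gamma)$.}
Duke Math. J. 53 (1986), 691--731.

\bibitem[FL18]{FL18}
T. Finis and E. Lapid.
\textit{An approximation principle for congruence subgroups II: application to the limit multiplicity problem.}
Math. Z. 289 (2018), 1357--1380.

\bibitem[FLM15]{FLM15}
T. Finis, E. Lapid, and W. M\"uller.
\textit{Limit multiplicities for principal congruence subgroups of $\mathrm{GL}(n)$ and $\mathrm{SL}(n)$.}
J. Inst. Math. Jussieu 14 (2015), 589--638.

\bibitem[GLMS26]{GLMS26}
I. Glazer, E. Lapid, Z. Mao, and M. Shusterman.
\textit{Linear support bounds for supercuspidal matrix coefficients of $p$-adic groups.}
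arXiv:2611.27688.

\bibitem[HJ18]{HJ18}
L. Hillairet and C. Judge.
\textit{Hyperbolic triangles without embedded eigenvalues.}
Ann. of Math. (2) 187 (2018), 301--377.

\bibitem[Hr10]{Hr10}
G. C. Hruska.
\textit{Relative hyperbolicity and relative quasiconvexity for countable groups.}
Algebr. Geom. Topol. 10 (2010), 1807--1856.

\bibitem[Ka76]{Ka76}
T. Kato.
\textit{Perturbation theory for linear operators.}
Second edition. Springer-Verlag, 1976.

\bibitem[LP76]{LP76}
P. D. Lax and R. S. Phillips.
\textit{Scattering theory for automorphic functions.}
Annals of Mathematics Studies, 87. Princeton University Press, 1976.

\bibitem[Lu01]{Lu01}
W. Luo.
\textit{Nonvanishing of $L$-values and the Weyl law.}
Ann. of Math. (2) 154 (2001), 477--502.

\bibitem[Mi76]{Mi76}
J. J. Millson.
\textit{On the first Betti number of a constant negatively curved manifold.}
Ann. of Math. (2) 104 (1976), 235--247.

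\bibitem[MM22]{MM22}
A. Minasyan and L. Mineh.
\textit{Quasiconvexity of virtual joins and separability of products in relatively hyperbolic groups.}
arXiv:2207.03362.

\bibitem[PS85]{PS85}
R. S. Phillips and P. Sarnak.
\textit{On cusp forms for co-finite subgroups of $\mathrm{PSL}(2,\R)$.}
Invent. Math. 80 (1985), 339--364.

\bibitem[PS94]{PS94}
R. S. Phillips and P. Sarnak.
\textit{Cusp forms for character varieties.}
Geom. Funct. Anal. 4 (1994), 93--118.

\bibitem[RS87]{RS87}
J. Rohlfs and B. Speh.
\textit{On limit multiplicities of representations with cohomology in the cuspidal spectrum.}
Duke Math. J. 55 (1987), 199--211.

\bibitem[Sa89]{Sa89}
G. Savin.
\textit{Limit multiplicities of cusp forms.}
Invent. Math. 95 (1989), 149--159.

\bibitem[Se90]{Se90}
A. Selberg.
Remarks on the distribution of poles of Eisenstein series.
In \textit{Festschrift in honor of I. I. Piatetski-Shapiro, Part II}, 251--278. Weizmann, 1990.

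\bibitem[Th73]{Th73}
L. E. Thomas.
\textit{Time dependent approach to scattering from impurities in a crystal.}
Comm. Math. Phys. 33 (1973), 335--343.

\bibitem[Wo94]{Wo94}
S. A. Wolpert.
\textit{Disappearance of cusp forms in special families.}
Ann. of Math. (2) 139 (1994), 239--291.

\end{thebibliography}
\end{document}
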